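\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Kb}{\overline{K}}

\title{The Shafarevich Conjecture for Complete Intersections in Abelian Varieties over Global Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We extend Lu's finiteness theorem for complete intersections in an abelian variety to global fields of positive characteristic, and to all dimensions, codimensions and ample classes. In characteristic $p$ we prove finiteness whenever $p$ exceeds the absolute value $N$ of the Euler characteristic, and we show that some such hypothesis is necessary. More generally, for every $p\nmid N$ we prove a height inequality of Szpiro type for semistable subvarieties with ample normal bundle, simple tangent bundle and nonzero Kodaira--Spencer class. The main tool is a characteristic polynomial for the Kodaira--Spencer class along the Gauss map.
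\end{abstract}
\tableofcontents

\section{Introduction}
Let $K$ be a global field, that is, a number field or the function field of a curve over a finite field. Let $A$ be an abelian variety of dimension $n$ over $K$, and let $S$ be a finite set of places containing the archimedean ones and those at which $A$ has bad reduction. For $v\notin S$, the variety $A$ extends to an abelian scheme over the local ring $\cO_v$. A subvariety has \textit{good reduction} at $v$ when its closure in this scheme is smooth over $\cO_v$.

\begin{defn}
Let $1\le r<n$, and let $\phi=(\phi_1,\dots,\phi_r)$ be ample N\'eron--Severi classes on $A_{\Kb}$. A smooth subvariety $X\subset A$ of codimension $r$ is a \textit{complete intersection of type $\phi$} if $X_{\Kb}$ is the scheme-theoretic intersection of hypersurfaces in these classes. The absolute value of its Euler characteristic is
\[N(\phi)=\sum_{e_1+\dots+e_r=n,\ e_i\ge1}\phi_1^{e_1}\cdots\phi_r^{e_r}.\]
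We call $X$ \textit{nondivisible} if its stabilizer in $A$ is trivial.
\end{defn}

In positive characteristic, $A$ is \textit{isotrivial} if $A_{\Kb}$ can be defined over a finite field. After a finite extension of $K$, such an $A$ comes from a subfield $\mathbb{F}_q\subset K$. Raising the coefficients of the equations of $X$ to the $q$th power then gives another subvariety of $A$, the \textit{Frobenius twist}, with the same places of bad reduction. Our finiteness theorem reads as follows.

\begin{thm}\label{thm:main}
Let $\mathcal{C}$ be the set of complete intersections of type $\phi$ in $A$ which are defined over $K$ and have good reduction outside $S$.
\begin{enumerate}
\item If $K$ has characteristic $p>N(\phi)$ and $A$ is not isotrivial, then $\mathcal{C}$ is finite up to translation.
\item If $K$ has characteristic $p>N(\phi)$ and $A$ comes from $\mathbb{F}_q\subset K$, then $\mathcal{C}$ is finite up to translation and Frobenius twist.
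\item If $K$ is a number field, then the nondivisible members of $\mathcal{C}$ are finite in number up to translation.
\end{enumerate}
\end{thm}

The closest earlier results concern number fields. Lu \cite[Theorem 1.2]{lu} proves (3) when the $\phi_i$ are multiples of one class and $n\ge 10r^4+1000$, or when they are equal and $n\ge10r^2+1000$. Lawrence and Sawin \cite{ls} treat $r=1$, with some exceptions when $n=3$. Kr\"amer and Maculan \cite{km,km2} treat many subvarieties of dimension less than $(n-1)/2$. All of these works use the $p$-adic method of Lawrence and Venkatesh \cite{lv}, and none of them bounds heights.

In characteristic $p$, Szpiro \cite{szpiro} proved a height inequality and a finiteness theorem for semistable curves with nonzero Kodaira--Spencer class; see \cite{lsz,sx} for later inequalities, also for curves. In higher dimension, boundedness over complex function fields \cite{kl} depends on Hodge theory and vanishing theorems, which are not available in characteristic $p$. Our principal new result is a version of Szpiro's theorem in every dimension. It applies to the following class, which contains all complete intersections (Lemma \ref{lem:ci}).

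\begin{defn}
A smooth, geometrically connected subvariety $X\subset A$ of dimension $0<d<n$ is \textit{admissible} if its normal bundle is ample and every endomorphism of $T_X$ is a scalar. It is \textit{semistable} at $v$ if it has a proper model over $\cO_v$ with an \'etale cover by schemes \'etale over $\cO_v[z_0,\dots,z_d]/(z_0\cdots z_j-b)$, where $0\le j\le d$ and $0\ne b\in\cO_v$ may vary.
\end{defn}

\begin{thm}\label{thm:height}
Let $K$ have characteristic $p$. Fix a projective embedding of $A$, a polynomial $Q$, and a positive integer $N$ prime to $p$. There are a constant $c$ and a finite extension $K'/K$, independent of $S$, with the following property.

Let $X\subset A$ be admissible, with Hilbert polynomial $Q$, Euler characteristic $\pm N$, nonzero Kodaira--Spencer class, and good reduction outside $S$. Suppose that $p>N$, or that $X$ is semistable at every place of $S$. Then $X$ has a translate over $K'$ whose Hilbert point has logarithmic height at most
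\[c\,(1+\deg S).\]
Up to translation there are at most $e^{c(1+\deg S)}$ such $X$.
\end{thm}

The count is thus polynomial in the product of the norms of the places of $S$. Frobenius twists show that the Kodaira--Spencer hypothesis is needed. For complete intersections it is automatic when $A$ has nonzero Kodaira--Spencer class. Semistability cannot be dropped either.

\begin{thm}\label{thm:counter}
Let $K$ be any global field of characteristic $p$, and let $1\le r<n$. There exist a nonisotrivial $A$ of dimension $n$, a type $\phi$ and a set $S$ such that $\mathcal{C}$ is infinite up to translation and all its members have nonzero Kodaira--Spencer class. If $p>n$, one can take $p\nmid N(\phi)$.
\end{thm}

Here is the idea of Theorem \ref{thm:height} when $A$ is constant. A general invariant form $\omega$ has $N$ zeros on $X$. As $X$ moves with a parameter $t\in K$, we pair $\omega$ with the velocity of each zero. The resulting $N$ quantities are the roots of a polynomial $\Phi_X(T,\omega)$. Its coefficients are pluridifferentials on the base curve with logarithmic poles along $S$, so they have small height. A trace argument shows that $\Phi_X$ determines $X$ up to translation and finitely many choices, unless the Kodaira--Spencer class vanishes. For nonconstant $A$ we measure velocities using the maximal abelian subvariety of the first jet space, a device taken from Buium and Voloch \cite{bv}. The definition of $\Phi_X$ is modeled on Hitchin's characteristic polynomial of a Higgs field.

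Over number fields we keep Lu's reduction to a statement about Tannaka groups, and prove that statement without restrictions on $n$ and $\phi$. The terminology is recalled in Section \ref{sec:nf}.

\begin{thm}\label{thm:tannaka}
In characteristic zero, every nondivisible complete intersection of dimension at least $2$ has big Tannaka group.
\end{thm}

The proof uses the relation between weights and Gauss maps found by Kr\"amer \cite{kramer} and developed in \cite{jklm}. A trace argument for $2$-forms takes the place of the combinatorial estimates of \cite{ls,lu}.

Two limitations remain. We do not know whether the semistable case of Theorem \ref{thm:height} holds when $p\mid N$. Over number fields we obtain no height bound, and we retain Lu's nondivisibility hypothesis.

Section \ref{sec:gauss} treats Gauss maps, and Section \ref{sec:ks} constructs $\Phi_X$. Section \ref{sec:ff} proves the results in characteristic $p$, and Section \ref{sec:nf} those in characteristic zero. Throughout, $d=\dim X$, $r=n-d$ and $\fa=\operatorname{Lie}A$. Translations are by points of $A(\Kb)$.

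\section{Gauss Maps and Their Intermediate Covers}\label{sec:gauss}
In this section the ground field $k$ is algebraically closed, and $X\subset A$ is smooth and connected with $0<d<n$.

\subsection{A Review of the Gauss Map}
Write $C_x\subset\fa^\vee$ for the conormal space at $x\in X$, and $P$ for the projective space of lines in $\fa^\vee$. The variety
\[\Lambda=\{(x,[\omega])\in X\times P:\omega\in C_x\}\]
is a projective bundle over $X$, of total dimension $n-1$. The \textit{Gauss map} is the projection $\gamma:\Lambda\to P$. It is finite exactly when the normal bundle is ample. In that case it is flat and surjective, so the spaces $C_x$ cover $\fa^\vee$. Its fibers are the zero schemes of invariant forms on $X$, so its degree is $N=c_d(\Omega^1_X)$, the absolute value of the Euler characteristic.

\begin{lemma}\label{lem:semilinear}
Suppose that $X$ has ample normal bundle, and that $\eta:\fa^\vee\to\fa^\vee$ satisfies $\eta(C_x)\subset C_x$ for all $x$. If $\eta$ is linear, it is a scalar. If $k$ has characteristic $p$ and $\eta$ is $p^a$-linear with $a\ge1$, then $\eta=0$.
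\end{lemma}
\begin{proof}
We claim that in both cases a nonzero $\eta$ is bijective. For a subspace $W\subset\fa^\vee$, the preimage of $\mathbb{P}(W)$ in $\Lambda$ has dimension $\dim W-1$. Hence $\dim(W\cap C_x)\le\max(0,\dim W-d)$ for general $x$. Let $w\ge1$ be the rank of $\eta$. Applying the bound to the kernel and to the image gives
\[\min(r,w)\le\dim\eta(C_x)\le\max(0,w-d).\]
This forces $r\le w-d$, that is, $w=n$.

In the linear case, apply the claim to $\eta$ minus an eigenvalue. A bijective $p^a$-linear map has finitely many fixed vectors, and every stable subspace is spanned by fixed vectors. The $C_x$ would then be finitely many proper subspaces covering $\fa^\vee$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:ci}
A complete intersection $X$ of type $\phi$ is admissible, and $N=N(\phi)$. Its preimage under any \'etale isogeny is connected, and $H^1(A,\cO_A)\to H^1(X,\cO_X)$ is injective. If $d\ge2$, then $H^0(X,\Omega^1_X)=\fa^\vee$.
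\end{lemma}
\begin{proof}
The inverse of an ample line bundle $\mathcal{L}$ on $A$ has cohomology only in degree $n$, in any characteristic. The Koszul resolution therefore gives $H^i(A,\mathcal{I}_X)=0$ for $i\le d$, and $H^i(X,\mathcal{L}^{-1})=0$ for $i<d$. The first vanishing gives the injectivity and the connectedness of $X$. It applies equally to preimages of $X$, which are again complete intersections.

The normal bundle is a sum of ample line bundles, and $c(\Omega^1_X)=\prod(1-\phi_i)^{-1}$ gives $N=N(\phi)$. For $d\ge2$, the second vanishing and the conormal sequence give $H^0(X,\Omega^1_X)=\fa^\vee$. An endomorphism of $T_X\subset\fa\otimes\cO_X$ is then induced by an endomorphism of $\fa$, whose transpose is a scalar by Lemma \ref{lem:semilinear}. For $d=1$, the bundle $T_X$ has rank one.
\end{proof}

\begin{lemma}\label{lem:maps}
Let $Y$ be a smooth connected projective variety of dimension $s\ge1$, and let $\xi,\theta$ be ample classes on $Y,A$. Up to translation, there are finitely many morphisms $f:Y\to A$ with $f^*\theta\cdot\xi^{s-1}$ below a given bound.
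\end{lemma}
\begin{proof}
This number is a positive definite quadratic form on the lattice $\operatorname{Hom}(\operatorname{Alb}Y,A)$.
\end{proof}

\subsection{Traces to Intermediate Covers}
Assume now that $X$ is admissible and $N\ne0$ in $k$. Then $L=k(\Lambda)$ is separable over $F=k(P)$. Let $x\in A(L)$ be the projection $\Lambda\to A$. After choosing a basis, write $\omega=(\omega_1,\dots,\omega_{n-1},1)\in\fa^\vee\otimes F$ for the generic point of $P$.

The trace $\sigma(X)=\Tr_{L/F}x$, taken in the group $A$, is a rational map from $P$ to $A$ and hence a constant. It satisfies $\sigma(X+a)=\sigma(X)+Na$. We call $X$ \textit{centered} if $\sigma(X)=0$. Thus $X$ has at least one and at most $N^{2n}$ centered translates.

\begin{lemma}\label{lem:trace}
Let $F\subset F_1\subset L$ be an intermediate field, let $\Sigma$ be the normalization of $P$ in $F_1$, and put $y=\Tr_{L/F_1}x$. Then $y$ comes from a morphism $X\to A$. If $dy\ne0$, then $\Lambda\to\Sigma$ is \'etale.
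\end{lemma}
\begin{proof}
The rational map $y$ from the smooth variety $\Lambda$ to $A$ is a morphism. It is constant on the fibers of the projective bundle $\Lambda\to X$, so it factors through $X$.

By the definition of $\Lambda$ we have $\omega(dx)=0$ in $\Omega^1_{L/k}$. Summing this relation over the conjugates of $x$ over $F_1$ gives $\omega(dy)=0$. Hence the differential of $y:X\to A$ maps each tangent space of $X$ into itself. By admissibility, $dy=c\,dx$ for some $c\in k$.

If $c\ne0$, then $(y,\gamma):\Lambda\to A\times P$ is unramified, since $(x,\gamma)$ is an embedding. This map factors through $\Sigma$, because $y\in A(F_1)$ and $\Lambda$ is finite over the normal variety $\Sigma$. So $\Lambda\to\Sigma$ is unramified and dominant with normal target, and is therefore \'etale \cite[I.9]{sga1}.
\end{proof}

\section{The Kodaira--Spencer Polynomial}\label{sec:ks}
In this section and the next, $K$ has characteristic $p$. Fix $t\in K\setminus K^p$ and put $\partial=d/dt$, so that $\partial^p=0$ and $\ker\partial=K^p$. Let $X\subset A$ be admissible and defined over $K$, with $p\nmid N$. The objects $\Lambda,P,L,F$ are now taken over $K$.

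\subsection{Preliminaries on Jet Spaces}
For a smooth $K$-variety $Y$, let $JY\to Y$ be its first jet space, as in \cite{bv}. If $Y$ is given locally by equations $f(z)=0$, then $JY$ has the additional coordinates $z'$ and equations $f^\partial(z)+\sum_i f_{z_i}(z)z_i'=0$. Here $f^\partial$ is obtained by differentiating the coefficients of $f$. Local sections of $JY\to Y$ are the derivations of $\cO_Y$ extending $\partial$. So $JY$ is a torsor under $T_Y$, and its class in $H^1(Y,T_Y)$ is the \textit{Kodaira--Spencer class}.

If $R$ is a $K$-algebra with a derivation $D$ extending $\partial$, each $y\in Y(R)$ lifts to $\nabla y=(z(y),Dz(y))\in JY(R)$. These constructions are functorial and commute with products. In particular $J=JA$ is a commutative algebraic group, an extension of $A$ by the vector group $\fa$, and $\nabla$ is a homomorphism. The fiber $J_xX\subset J$ of $JX$ is a coset of $T_xX\subset\fa$.

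Multiplication by $p$ kills $\fa$. Hence $B=pJ$ is an abelian variety and $B\to A$ is an isogeny. Let $H=B\cap\fa$ be its kernel, a finite group scheme, so that $J/B=\fa/H$. Write $\rho$ and $\rho_0$ for the orders of $H$ and of its identity component $H^0$. For $\omega\in\fa^\vee$, the characteristic polynomial of multiplication by $\omega$ on $\cO(H)$ is
\[\wp(T,\omega)=\prod_{h\in H(\Kb)}(T-\omega(h))^{\rho_0}.\]
It is defined over $K$ and additive in $T$. By the Cayley--Hamilton theorem, the function $u\mapsto\wp(\omega(u),\omega)$ on $\fa$ vanishes on $H$. It therefore defines a function
\[\mu(j,\omega)=\sum_{|\alpha|=\rho}\mu_\alpha(j)\,\omega^\alpha\]
on $J\times\fa^\vee$, where the $\mu_\alpha:J\to\mathbb{G}_a$ are homomorphisms killing $B$. If the geometric point $j$ lies over $x\in A$, and $B_x$ is the set of points of $B$ over $x$, then
\begin{equation}\label{eq:mu}
\mu(j,\omega)=\prod_{b\in B_x}\omega(j-b)^{\rho_0}.
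\end{equation}

For $\omega\in C_x$, the value $\mu(j,\omega)$ does not depend on the choice of $j\in J_xX$. Local sections of $JX$ thus give a global section $\mu_X\in H^0(\Lambda,\gamma^*\cO(\rho))$.

\begin{defn}
The \textit{Kodaira--Spencer polynomial} of $X$ is the characteristic polynomial of $\mu_X$ along the finite flat map $\gamma$:
\[\Phi_X(T,\omega)=T^N+a_1(\omega)T^{N-1}+\dots+a_N(\omega),\qquad a_i\in H^0(P,\cO(i\rho)).\]
\end{defn}

\subsection{Bounding the Coefficients}
Normalize the absolute values by $\log|z|_v=-v(z)\deg v$. Let $h(\Phi_X)$ be the height of the vector of coefficients of $\Phi_X$.

\begin{prop}\label{prop:coeff}
Suppose that $X$ has good reduction outside $S$, and that either $p>N$ or $X$ is semistable at every place of $S$. Then $h(\Phi_X)\le c(1+\deg S)$, where $c$ depends only on $K$, $A$, $N$ and the choices of $t$ and coordinates.
\end{prop}
\begin{proof}
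Embed $A$ in projective space. On each standard affine chart, write each $\mu_\alpha$ as a polynomial over $K$ in the coordinates $z,z'$. Let $s$ bound the degrees of these polynomials. Let $\kappa_v$ be the maximum of $1$ and the $v$-adic absolute values of their coefficients, so that $\kappa_v=1$ for almost all $v$.

Consider a valued field extending $(K,v)$, with a derivation $D$ extending $\partial$. Suppose that $|Dz|\le\delta$ whenever $|z|\le1$, where $\delta\ge1$. Every point $y$ of $A$ over this field has integral coordinates in some chart, so
\begin{equation}\label{eq:local}
|\mu_\alpha(\nabla y)|\le\kappa_v\delta^s.
\end{equation}

Let $\pi$ be a uniformizer at $v$. Put $\tau=d/d\pi$ if $v\notin S$, and $\tau=\pi\,d/d\pi$ if $v\in S$. Write $\partial=g_v\tau$, and set $b_v=\kappa_v\max(1,|g_v|_v)^s$. Since $v(\partial\pi)=-v(dt)$, we have $\sum_v\log b_v\le c(1+\deg S)$. Give $F$ the Gauss norm at $v$, and extend it to an algebraic closure $\overline F$. It suffices to show that the roots of $\Phi_X$ in $\overline F$ have absolute value at most $b_v$, because the coefficients of $a_i$ are then bounded by $b_v^i$.

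Suppose first that $v\notin S$, or that $X$ is semistable at $v$. The smooth or semistable model has an \'etale cover by affine schemes $W$ to which $\tau$ extends. In the semistable case, take $\tau z_0=z_0\,\tau(b)/b$ and $\tau z_i=0$ for $i>0$, noting that $\tau(b)/b\in\cO_v$. The derivation $g_v\tau$ gives a lift $j:W_K\to JX$.

The special fiber of $W$ is reduced, so the local rings at its generic points are discrete valuation rings with uniformizer $\pi$. They are preserved by $\tau$. By \eqref{eq:local}, the regular functions $\mu_\alpha(j)$ on $W_K$ are bounded by $b_v$ for each of these valuations. As the special fiber is reduced, they lie in $\pi^m\cO(W)$, where $|\pi^m|_v=b_v$. By properness, every point of $X(\overline F)$ comes from a point of some $W$ over the valuation ring of $\overline F$. The roots of $\Phi_X$ are values of $\sum\mu_\alpha(j)\omega^\alpha$ at such points, which gives the bound.

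Suppose next that $v\in S$ and $p>N$. Extend $\tau$ to $F$ by $\tau\omega_i=0$, and then to $L$. It preserves the valuation ring of $F$. Each completion of $L$ above the Gauss norm has degree less than $p$ over the completion of $F$. It is therefore of the form $F'(\varpi)$, with $F'$ unramified, $\varpi^e=u\pi$ for a unit $u\in F'$, and $p\nmid e$. The derivation $\tau$ preserves the valuation ring of $F'$, and $\tau\varpi/\varpi=(1+\tau u/u)/e$ is integral. So \eqref{eq:local} applies to $x\in A(L)$, and it bounds $\mu_X=\mu(\nabla x,\omega)$ by $b_v$ at every such place of $L$.
\end{proof}

\subsection{Verifying Nondegeneracy}
We first determine what it means for $\mu_X$ to vanish. The group scheme $H$ can be nonreduced in general, and ruling this out is the main step.

\begin{prop}\label{prop:vanish}
If $\mu_X=0$, then the Kodaira--Spencer class of $X$ is zero. If moreover $X$ is a complete intersection, then $B\to A$ is an isomorphism, and its inverse maps $X$ into $JX$.
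\end{prop}
\begin{proof}
We may extend scalars to $\Kb$ in $J$, $JX$ and $B$. Let $x\in X$ and $j\in J_xX$. By \eqref{eq:mu}, one of the linear forms $\omega\mapsto\omega(j-b)$ vanishes on $C_x$. This means that $b\in J_xX$. Thus $B\cap JX$ surjects onto $X$.

Put $A'=B/H^0$, which is \'etale over $A$, and $J'=J\times_AA'$. Then $B$ embeds in $J'$, and $J'/B=\fa/H^0$. By the previous paragraph, the preimage of $X$ in $A'$ has a connected component $X'$ such that $B$ meets every fiber of $\mathcal{J}=JX\times_XX'\to X'$.

Let $a\ge0$ be minimal such that $\omega^{p^a}$ vanishes on $H^0$ for all $\omega\in\fa^\vee$, and suppose that $a\ge1$. Let $f_\omega:J'\to\mathbb{G}_a$ be the homomorphism which kills $B$ and equals $\omega^{p^a}$ on $\fa$. The invariant form $df_\omega$ vanishes on $\fa$, so it is the pullback of an invariant form $\eta(\omega)\in\fa^\vee$ on $A'$. The map $\eta$ is $p^a$-linear. It is nonzero: otherwise each $f_\omega$ would have a $p$th root, vanishing on $B$ and equal to $\omega^{p^{a-1}}$ on $\fa$, contrary to the minimality of $a$.

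Let $\epsilon_i$ be a basis of $\fa^\vee$, and let $\sum g_i\epsilon_i$ be a local section of the conormal bundle of $X'$. The fibers of $\mathcal{J}$ have the form $b+T_xX'$ with $b\in B$, so $\sum g_i^{p^a}f_{\epsilon_i}$ vanishes on $\mathcal{J}$. Differentiating shows that $\sum g_i^{p^a}\eta(\epsilon_i)$ is zero as a form on $\mathcal{J}$. Since $\mathcal{J}\to X'$ is smooth, it is zero on $X'$. Hence $\eta(C_x)\subset C_x$ for every $x\in X$, contradicting Lemma \ref{lem:semilinear}.

Therefore $H$ is \'etale, $A'=B$, and $X'\subset B\cap JX$. The cover $X'\to X$ is Galois, and its group is the stabilizer of $X'$ in $H$. An element of this stabilizer is a difference of two points of $J_xX$ for every $x$. It thus lies in every $T_xX$, and is zero because the $C_x$ cover $\fa^\vee$. So $X'$ is a section of $JX$, and the Kodaira--Spencer class vanishes. For a complete intersection, the stabilizer is all of $H$ by Lemma \ref{lem:ci}, and so $H=0$.
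\end{proof}

\begin{prop}\label{prop:nondeg}
Suppose that $X$ is centered and $\mu_X\ne0$. Put $F_1=F(\mu_X)$ and $y=\Tr_{L/F_1}x$. Then $y:X\to A$ has nonzero differential.
\end{prop}
\begin{proof}
Extend $\partial$ to a separable closure $F^s$ by $\partial\omega_i=0$. The map
\[M:A(F^s)\to F^s,\qquad M(z)=\mu(\nabla z,\omega),\]
is additive and Galois equivariant, and $M(x)=\mu_X$. Consequently
\[M(y)=[L:F_1]\,\mu_X,\qquad \Tr_{L/F}\mu_X=M(\sigma(X))=0.\]
Suppose that $dy=0$. Then $Jy:JX\to J$ is invariant under $T_X$, so it factors through the projective variety $X$. Each $\mu_\alpha\circ Jy$ is then a constant in $K$. Since $\nabla y=Jy(\nabla x)$, we get $M(y)\in F$. As $p\nmid N$, the first identity gives $\mu_X\in F$, and the second gives $\mu_X=0$, a contradiction.
\end{proof}

\section{Finiteness over Function Fields}\label{sec:ff}
\subsection{The Height Inequality}
\begin{prop}\label{prop:height}
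Fix $Q$ and $N$ with $p\nmid N$. There is a constant $c$ such that every centered admissible $X$ over $K$ with these invariants and with $\mu_X\ne0$ has a Hilbert point of height at most $c(1+h(\Phi_X))$.
\end{prop}
\begin{proof}
Work over $\Kb$. Consider pairs $(Y,\nu)$, where $Y\subset A$ is centered and admissible with invariants $Q,N$, and $\nu\in H^0(\Lambda_Y,\gamma^*\cO(\rho))$. They are parametrized by a scheme of finite type. Let $\Phi$ be the characteristic polynomial of $\nu$, and let $y$ be the trace of $x$ to $F(\nu)$.

The condition $dy\ne0$ is constructible. Indeed, call $\omega$ regular if $\gamma$ is \'etale over it and $\Phi(T,\omega)$ has the largest possible number of distinct roots. The condition says that there are a regular $\omega$ and a root such that the sum of the maps $dx\circ d\gamma^{-1}$, over the points of $\gamma^{-1}(\omega)$ where $\nu$ equals that root, is nonzero. By Chevalley's theorem, the pairs $(Y,\Phi)$ with $dy\ne0$ form a constructible set $Z$. It contains $(X,\Phi_X)$ by Proposition \ref{prop:nondeg}.

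The projection $(Y,\Phi)\mapsto\Phi$ has finite fibers on $Z$. To see this, note that $\Phi$ determines the extension $F(\nu)/F$, and hence the normal projective variety $\Sigma\to P$. By Lemma \ref{lem:trace}, $\Lambda_Y$ is an \'etale cover of $\Sigma$ of degree at most $N$. There are finitely many such covers, since $\pi_1(\Sigma)$ is topologically finitely generated \cite[X.2.9]{sga1}. For $\theta$ ample on $A$, the number $x^*\theta\cdot\gamma^*\cO(1)^{n-2}$ takes finitely many values in our bounded family. Lemma \ref{lem:maps} now leaves finitely many $Y$ up to translation, and so finitely many centered $Y$.

On an irreducible locally closed piece of $Z$, each affine coordinate of the Hilbert point of $Y$ is therefore algebraic over the field generated by the coefficients of $\Phi$. On a dense open subset, it satisfies a fixed monic equation whose coefficients are rational functions of $\Phi$. This gives the height bound on that subset, and noetherian induction gives it on all of $Z$.
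\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
The group $A(K)$ is finitely generated, so the points of $[N]^{-1}A(K)$ generate a finite separable extension $K'$. Every $X$ in the theorem has a centered translate over $K'$. The hypotheses on reduction and on the Kodaira--Spencer class persist over $K'$, and $\deg S$ grows by a bounded factor. Proposition \ref{prop:vanish} gives $\mu_X\ne0$ for this translate. Propositions \ref{prop:coeff} and \ref{prop:height}, applied over $K'$, give the height bound. A fixed projective space has at most $e^{c(1+h)}$ points over $K'$ of height at most $h$, which gives the count.
\end{proof}

\subsection{Frobenius Descent}
\begin{proof}[Proof of Theorem \ref{thm:main}(1) and (2)]
Fix a projective embedding of $A$, defined over $\mathbb{F}_q$ in case (2). The type $\phi$ determines $Q$ and $N$. After replacing $K$ by $K'$, it suffices to treat all centered complete intersections with invariants $Q,N$ and good reduction outside $S$. Those with $\mu_X\ne0$ are finite in number by Propositions \ref{prop:coeff} and \ref{prop:height}.

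Suppose that some $X$ has $\mu_X=0$. By Proposition \ref{prop:vanish}, $B$ is a section of $J\to A$. It defines a derivation $D$ of $\cO_A$ which extends $\partial$, is compatible with the group law, and preserves the ideal of every $X$ with $\mu_X=0$. The derivation $D^p$ is a vector field on $A$ vanishing at the origin, so $D^p=0$. Since $Dt=1$, we have $\cO_A=\ker D\otimes_{K^p}K$, and similarly for $D$-stable ideals. Thus $A$ descends to an abelian variety $A_1$ over $K^p$, and all these $X$ descend to centered complete intersections $X_1\subset A_1$.

Identify the places of $K^p$ with those of $K$. By the N\'eron--Ogg--Shafarevich criterion, $A_1$ has good reduction outside $S$. So does $X_1$, because closure commutes with flat base change and smoothness descends. We may therefore repeat the argument over $K^p$, with $t^p$ in place of $t$. This produces a sequence $A_e$ over $K^{p^e}$, independent of $X$. At each stage, all but finitely many of the remaining $X$ descend one step further.

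If the sequence is infinite, then $A$, with a polarization and a level structure prime to $p$, is defined over $(K^s)^{p^e}$ for all $e$. Its moduli point is then defined over $\bigcap_e(K^s)^{p^e}=\overline{\mathbb{F}}_p$, so $A$ is isotrivial. This proves (1).

In case (2) we have $J=A\times\fa$, and $A_e$ is the constant abelian variety over $K^{p^e}$. The $X$ which descend indefinitely have Hilbert points over the finite constant field, so there are finitely many of them. Write $q=p^f$. The $q$th power map is an $\mathbb{F}_q$-isomorphism $K^{p^e}\to K^{p^{e+f}}$ respecting places and the chosen derivations. Hence the $X$ which stop at stage $e+f$ are Frobenius twists of those which stop at stage $e$. Only finitely many stop at a stage less than $f$, which proves (2).
\end{proof}

\subsection{Counterexamples in Small Characteristic}
\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $E/K$ be an elliptic curve with $j(E)\notin K^p$, and put $A=E^n$. Then $A$ is nonisotrivial, with nonzero Kodaira--Spencer class. For a complete intersection $X$, a section of $JX$ would trivialize $JA|_X$. By the injectivity in Lemma \ref{lem:ci}, the class of $X$ is therefore nonzero too.

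We use Abhyankar's trick to construct a map $f:E\to\mathbb{P}^1$ which is \'etale over $\mathbb{A}^1$. Let $u:E\to\mathbb{P}^1$ be separable of degree $2$, and let $g\in K[z]$ be a nonconstant polynomial vanishing at its finite branch points. Put $f=u+g(u)^{-p}$. Then $df=du$ is nonzero away from the poles of $f$, and $f$ has degree $\delta=2(1+p\deg g)$. Let $\psi:A\to(\mathbb{P}^1)^n$ be the product of $n$ copies of $f$.

By Bertini's theorem, there is an intersection $Y$ of $r$ divisors of multidegree $(1,\dots,1)$, defined over $K$, which is transverse to all the strata $\{z_i=\infty\text{ for }i\in I\}$, including the one with $I=\emptyset$. Choose $S\ne\emptyset$ so that $E$, $f$, $Y$ and these properties extend over the ring $\cO_{K,S}$ of $S$-integers. For $b\in\cO_{K,S}$, the translation $z_1\mapsto z_1+b$ preserves the strata, so the image $Y_b$ of $Y$ is still transverse to them. At each point, the image of $d\psi$ contains the tangent space of the smallest stratum through the image point. Hence $X_b=\psi^{-1}(Y_b)$ is a complete intersection with good reduction outside $S$. Its type is independent of $b$, and
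\[N=\binom{n-1}{r-1}\,n!\,\delta^n,\]
which is prime to $p$ if $p>n$.

The map $b\mapsto X_b$ from $\mathbb{A}^1$ to the Hilbert scheme is nonconstant. Otherwise $X_0$ would be stable under the first factor $E$, contradicting the ampleness of its normal bundle. A translation orbit in the Hilbert scheme is an abelian variety, so it contains $X_b$ for only finitely many $b$. Since $\cO_{K,S}$ is infinite, the theorem follows.
\end{proof}

\section{Finiteness over Number Fields}\label{sec:nf}
\subsection{Reduction to the Tannaka Group}
In characteristic zero, convolution of perverse sheaves attaches to $X$ a reductive group with a representation $V$ of dimension $N$ \cite[\S1.2]{jklm}. Let $G$ be the derived group of its identity component. The Tannaka group is \textit{big} if $G$ is $\mathrm{SL}(V)$, $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. Which of these occurs is then dictated by the symmetry of $X$ and the parity of $d$ \cite[\S1.4]{jklm}. Put $h^q=|\chi(X,\Omega^q_X)|$.

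\begin{thm}[{\cite[Theorem 4.10]{jklm}, \cite[Proposition 3.7]{lu}, \cite[Theorem D]{km}}]\label{thm:lv}
Let $T$ be a smooth, geometrically connected variety over a number field $K$. Let $\mathcal{X}\subset A\times T$ be a smooth family whose geometric generic fiber is a nondivisible complete intersection with big Tannaka group, and is not a translate of a subvariety of $A_{\Kb}$. Then, for any finite set of places $S'$, the $S'$-integral points of a flat model of $T$ are not Zariski dense.
\end{thm}

The first reference gives big monodromy, and the second gives $2\sum(h^q)^2\le(\sum h^q)^2$. These are the two hypotheses of the third.

\begin{proof}[Proof of Theorem \ref{thm:main}(3), assuming Theorem \ref{thm:tannaka}]
For $d=1$, combine the Shafarevich conjecture for curves \cite{faltings} with Lemma \ref{lem:maps}. For $d\ge2$ we argue as in \cite[\S4.1]{lu}. Our subvarieties are $S$-integral points of the Hilbert scheme of smooth subvarieties. Let $T_0$ be an irreducible component of their Zariski closure in its generic fiber. It is geometrically irreducible, since its rational points are dense. The nondivisible complete intersections of type $\phi$ form a constructible set, so the geometric generic member of $T_0$ is one of them.

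Choose a resolution $T\to T_0$, and spread it out to a proper map after enlarging $S$. A dense set of integral points lifts to $T$. By Theorems \ref{thm:tannaka} and \ref{thm:lv}, the generic member is a translate of a constant subvariety. Translation orbits are closed, so $T_0$ lies in a single orbit.
\end{proof}

We now prove Theorem \ref{thm:tannaka}. We may work over $\mathbb{C}$. By \cite[Theorem A, Remark 6.3, Corollary 5.15]{jklm}, $G$ is simple and $V$ is minuscule. If the group is not big, then $V$ is one of the following:
\begin{enumerate}
\item a spin or half-spin representation, or a representation of $E_6$ or $E_7$ of dimension $27$ or $56$;
\item the $k$th wedge power of the standard representation of $\mathrm{SL}_m$, with $2\le k\le m/2$ and $m\ge5$.
\end{enumerate}
The case $(m,k)=(4,2)$ is omitted because it is the standard representation of $\mathrm{SO}_6$.

\subsection{The Spin and Exceptional Cases}
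If $r=1$, then $N$ is divisible by $n!$, hence by $6$, which excludes (1). Suppose that $r\ge2$. Each monomial $\phi^e=\phi_1^{e_1}\cdots\phi_r^{e_r}$ of degree $n$ is at least $n!$, by \cite[Theorem 1.6.1]{laz} and Riemann--Roch. So $N\ge\binom{n-1}{r-1}n!\ge72$, which excludes $E_6$ and $E_7$.

Lu's formulas \cite[Propositions 3.5 and 3.6]{lu} give
\[h^0=\sum_e\frac{\phi^e}{e_1!\cdots e_r!},\qquad h^1=\sum_e\frac{\phi^e}{e_1!\cdots e_r!}\sum_i(2^{e_i}-e_i-1),\]
with $e$ as in the definition of $N(\phi)$. We have $2^{e_i}-e_i-1\ge e_i-1$, strictly if $e_i\ge3$. Each of the $r$ terms with some $e_i=d+1$ contributes at least $n$ to $h^0$. Hence
\begin{equation}\label{eq:hodge}
h^1>d\,h^0,\qquad h^0\ge2n>2d+2.
\end{equation}

By \cite[Theorem C and \S1.3]{klm}, some cocharacter of $\mathbb{G}_m\cdot G$ has weights $0,\dots,d$ on $V$, with multiplicities $h^0,\dots,h^d$. For a spin group of rank $\ell$, these weights are, up to a shift, the numbers $\frac12\sum_{i=1}^\ell\pm a_i$ for some rational $a_i\ge0$. All sign patterns occur in type $B$, and those of one parity in type $D$.

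In type $B$, or if some $a_i=0$, we get $\sum h^qz^q=h^0\prod_{a_i\ne0}(1+z^{a_i})$. The $a_i$ are then integers with sum $d$, so $h^1\le dh^0$. In the remaining case, the lowest weight has multiplicity at most $\ell$. Changing signs in pairs gives at least $\lfloor(\ell-1)/2\rfloor$ successive increases of the weight, so $h^0\le\ell\le2d+2$. Both conclusions contradict \eqref{eq:hodge}.

\subsection{The Wedge Power Case}
\begin{lemma}\label{lem:simple}
If $X$ is a complex complete intersection with $d\ge2$, every endomorphism of $\bigwedge^2T_X$ is a scalar.
\end{lemma}
\begin{proof}
Since $K_X$ is ample, $X$ has a K\"ahler--Einstein metric of negative Ricci curvature. Holomorphic endomorphisms of $\bigwedge^2T_X$ are parallel \cite[Chapter III]{kob}, so it suffices to show that the restricted holonomy group is $U(d)$.

By the Lefschetz theorem, $\pi_1(X)=\pi_1(A)$. Connected finite \'etale covers of $X$ are thus complete intersections, and their tangent bundles are indecomposable by Lemma \ref{lem:ci}. So the universal cover has a single de Rham factor. It is not a symmetric space, since $X$ would then be an aspherical manifold of real dimension $2d<2n$ with fundamental group $\mathbb{Z}^{2n}$. Berger's classification \cite[Chapter 10]{besse} leaves only $U(d)$.
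\end{proof}

Suppose that we are in case (2). By \cite[Theorem 7.4]{jklm}, there are an integer $e\ge1$ and a subvariety $Z\subset A$ such that the conormal variety of $[e]X$ is the $k$th alternating power of that of $Z$. Explicitly, let $y_1,\dots,y_m\in A(\overline F)$ be the geometric generic fiber of the Gauss map of $Z$. Then the conjugates of $x$ can be indexed by the $k$-element subsets $I\subset\{1,\dots,m\}$ so that
\[e\,x_I=\sum_{i\in I}y_i.\]
These sums are distinct because $X$ is nondivisible. The Galois group is therefore transitive on $k$-element subsets. By \cite{lw} it is also transitive on points and on unordered pairs.

Let $\widetilde L$ be a finite Galois extension of $F$ over which all these points are defined, and let $\widetilde\Lambda$ be a smooth projective model of it. Put $Y_i=dy_i\in\Omega^1_{\widetilde L}\otimes\fa$. We regard $Y_i$ as a linear map with values in $\fa_{\widetilde L}$, and also as an element of degree two in the exterior algebra on $\Omega^1_{\widetilde L}\oplus\fa_{\widetilde L}$. Its square $Y_i^2$ is, up to a nonzero constant, the second exterior power of the linear map. We have $\omega(Y_i)=0$. Also $\sum_iY_i=0$, because $\sum y_i\in A(F)$ is constant.

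The components of $\sum_{i\in I}Y_i^2$ are regular $2$-forms on $\widetilde\Lambda$, invariant under the stabilizer of $I$. They descend to regular forms on $\Lambda$, and then to $X$. This gives a map $\bigwedge^2T_X\to\bigwedge^2\fa\otimes\cO_X$. Its image at $x$ lies in $\bigwedge^2\ker\omega$ for every $\omega\in C_x$, and so in $\bigwedge^2T_xX$. By Lemma \ref{lem:simple} and transitivity, there is a constant $c\in\mathbb{C}$ such that
\begin{equation}\label{eq:key}
\sum_{i\in I}Y_i^2=c\Big(\sum_{i\in I}Y_i\Big)^2\quad\text{for all }I.
\end{equation}
The next two lemmas contradict each other, and so complete the proof of Theorem \ref{thm:tannaka}.

\begin{lemma}
We have $c\ne0$.
\end{lemma}
\begin{proof}
If $c=0$, varying $I$ in \eqref{eq:key} gives $Y_i^2=0$ for all $i$. Thus $Z$ is an irreducible curve. Let $g$ be the genus of its normalization. For a regular $1$-form $\alpha$ on the normalization, $\sum_{i\in I}y_i^*\alpha$ descends to $X$. If it vanishes for one $I$, it vanishes for all $I$, and then $\alpha=0$. So $g\le n$ by Lemma \ref{lem:ci}. The $y_i$ are zeros of $\omega$ on this curve, whence $5\le m\le2g-2\le2n-2$. Therefore $n\ge4$ and
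\[n!\le N=\binom mk\le\binom{2n-2}{n-1}<n!,\]
which is absurd.
\end{proof}

\begin{lemma}
We have $c=0$.
\end{lemma}
\begin{proof}
Suppose that $c\ne0$, and put $U_{ab}=Y_a-Y_b$. For distinct $a,b,i,j$, fix $k-2$ further indices. Consider the four sets $I$ obtained by adding one of $a,b$ and one of $i,j$. The alternating sum of \eqref{eq:key} over these sets gives
\begin{equation}\label{eq:orth}
U_{ab}\,U_{ij}=0.
\end{equation}

All the $U_{ab}$ have the same rank $s$ as linear maps. If $s\le1$, all their squares vanish, and by polarization so do all their products. Since $\sum Y_i=0$, this gives $(dx_I)^2=0$, contrary to $d\ge2$. In general $U_{ab}$ is a nondegenerate element of $\bigwedge^2W$ for a subspace $W$ of dimension $2s$, and multiplication by it is injective on $\bigwedge^lW$ for $l<s$. So \eqref{eq:orth} excludes $s\ge3$. Hence $s=2$, and \eqref{eq:orth} forces $U_{ij}\in\bigwedge^2W$. In particular $U_{ab}$ and $U_{ij}$ have the same image in $\fa_{\widetilde L}$.

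For $m\ge5$, any two pairs are joined by a chain of successively disjoint pairs. So all $U_{ab}$ have the same image, a Galois-stable plane, and this plane contains the image of every $dx_I$. Thus $d=2$, and the morphism $(x,\omega)\mapsto T_xX$ from $\Lambda$ to the Grassmannian factors through the finite map $\gamma$. If $r\ge2$, the induced morphism on $P$ contracts the linear spaces $\mathbb{P}(C_x)$, so it is constant. This is impossible because the $C_x$ cover $\fa^\vee$. Hence $r=1$ and $n=3$.

Now $\widetilde\Lambda$ is a surface. Choose coordinates in which the class of $X$ is $\sqrt{-1}\sum dz_l\wedge d\bar z_l$. For a morphism $f:\widetilde\Lambda\to A$, put
\[\theta(f)=f^*[X],\qquad \beta(f)=\big(f^*(dz_l\wedge dz_{l'})\big)_{l<l'}.\]
Both are quadratic in $f$. The class $\theta(f)$ is nef, and $\theta(f)^2=\|\beta(f)\|^2$ for a suitably scaled $L^2$ norm.

Let $u=y_a-y_b$ and $v=y_i-y_j$, with distinct indices. By \eqref{eq:orth}, $\beta(u+v)=\beta(u)+\beta(v)$. Since $\cO_A(X)|_X=\gamma^*\cO(1)$, the class $\theta(x_I)$ is independent of $I$. The same alternating sum then gives $\theta(u+v)=\theta(u)+\theta(v)$. Writing $w_{ab}=\beta(y_a-y_b)$ and comparing squares, we find
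\begin{equation}\label{eq:positive}
\operatorname{Re}\langle w_{ab},w_{ij}\rangle=\theta(u)\cdot\theta(v)\ge0.
\end{equation}

Fix $a,b$, and let $R$ be the sum of $w_{ij}$ over unordered pairs disjoint from $\{a,b\}$. The sum over all unordered pairs consists of regular $2$-forms on $P$, so it is zero. By polarization, \eqref{eq:orth} gives $w_{ai}+w_{bj}=w_{ab}+w_{ij}$. Summing over ordered pairs $(i,j)$ disjoint from $\{a,b\}$ yields
\[-(m-3)(w_{ab}+R)=(m-2)(m-3)w_{ab}+2R.\]
Hence $R=-(m-3)w_{ab}$, and \eqref{eq:positive} forces $w_{ab}=0$. This contradicts $s=2$.
\end{proof}

\end{document}
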